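\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{introtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{se}[theorem]{}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{definition*}{Definition}

\renewcommand{\tilde}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cB}{\mathcal{B}}
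\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Hearing a drum with fluxes]{Hearing the shape of a drum \\ with Aharonov--Bohm fluxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Solenoids through a plane domain turn its Dirichlet zeta function into a family of Dirichlet series, indexed by the fluxes. We prove that such families determine the domain, with no assumption on its boundary and no knowledge of where the solenoids are. With two solenoids, the lowest eigenvalue alone, for small fluxes, determines every bounded simply connected domain. With the whole spectrum, one solenoid at almost any point is enough. With four solenoids in general position, the domain may have arbitrary holes. The proofs continue the spectrum to negative integer fluxes, where it reveals extremal problems in the Bergman space.
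\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The Dirichlet spectrum of a bounded plane domain does not determine its shape: Gordon, Webb and Wolpert \cite{GWW} answered the question of Kac \cite{Kac} with two simply connected polygons. Positive answers, such as those in \cite{Zelditch} and \cite{HZ}, make strong assumptions on the boundary. Cornelissen and de Jong \cite{CdJ} proposed to replace the single spectral zeta function by a family, and proved that a family indexed by smooth functions detects isometries of closed manifolds. As they point out, that index set already requires knowledge of the manifold. In number theory one indexes by characters instead, and the resulting $L$-series determine a number field \cite{CdSLMS}. A simply connected drum, like the field of rational numbers, has no nontrivial unramified characters, but it has ramified ones. In this paper, we show that ramification at one or two points suffices to hear its shape.

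By a \emph{domain} we mean any nonempty bounded connected open set $\Omega\subset\C$. Let $\bp=(p_1,\dots,p_J)$ be distinct points of $\Omega$, the \emph{solenoids}, and let $\alpha\in\R^J$ be their \emph{fluxes}. The Aharonov--Bohm operator is the Friedrichs extension from $C_c^\infty(\Omega\setminus\bp)$ of
$$H_\alpha=-(\nabla+i\bA)^2,\qquad \bA=\sum_l\alpha_l\nabla\arg(w-p_l).$$
It is the Dirichlet Laplacian twisted by the character that sends a small loop around $p_l$ to $e^{2\pi i\alpha_l}$. We denote its eigenvalues by $\lambda_1(\alpha)\leqslant\lambda_2(\alpha)\leqslant\cdots$, and put
$$\zeta(s;\alpha):=\tr(H_\alpha^{-s})=\sum_k\lambda_k(\alpha)^{-s}.$$
A tilde always refers to a second marked domain $(\tilde\Omega,\tilde\bp)$. We fix once and for all a set $\cF\subset(0,\frac12]$ that accumulates at $0$, for example $\cF=\{1/n : n\geqslant n_0\}$.

\begin{introtheorem}\label{two}
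Let $\Omega$ and $\tilde\Omega$ be simply connected domains, each with two solenoids. The following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] $\lambda_1(\alpha)=\tilde\lambda_1(\alpha)$ for all $\alpha\in\cF^2$.
\item[\textup{(ii)}] $\zeta(\,\cdot\,;\alpha)=\tilde\zeta(\,\cdot\,;\alpha)$ for all $\alpha\in\R^2$.
\item[\textup{(iii)}] A Euclidean isometry maps $(\Omega,p_1,p_2)$ to $(\tilde\Omega,\tilde p_1,\tilde p_2)$.
\end{enumerate}
\end{introtheorem}

\begin{remarks*}
\mbox{ }

- No map between the domains is given in advance, and the positions of the solenoids are part of the conclusion. Thus the countably many numbers $\lambda_1(1/m,1/n)$ form a complete invariant, whose labels do not refer to the domain.

- There is no smoothness, convexity, symmetry or genericity assumption. For instance, the fundamental tone tells the drums of \cite{GWW} apart, wherever the solenoids are placed.
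\end{remarks*}

If we listen to all eigenvalues, a single solenoid will do.

\begin{introtheorem}\label{one}
Every simply connected domain $\Omega$ contains a meagre set $E$ of measure zero with the following property. Let $p\in\Omega\setminus E$, and let $(\tilde\Omega,\tilde p)$ be any simply connected domain with one solenoid. Then $\zeta(\,\cdot\,;\alpha)=\tilde\zeta(\,\cdot\,;\alpha)$ for all $\alpha\in\cF$ if and only if a Euclidean isometry maps $(\Omega,p)$ to $(\tilde\Omega,\tilde p)$.
\end{introtheorem}

With more solenoids, we can allow holes, even infinitely many. No flux passes through the holes.

\begin{introtheorem}\label{four}
Let $\Omega$ and $\tilde\Omega$ be arbitrary domains, each with four solenoids. Assume that the Green functions of $\Omega$ with poles at $p_2$ and $p_3$ have linearly independent gradients at $p_1$. Then $\zeta(\,\cdot\,;\alpha)=\tilde\zeta(\,\cdot\,;\alpha)$ for all $\alpha\in\cF^4$ if and only if, after a Euclidean isometry, $\bp=\tilde\bp$ and the two domains differ by a set of capacity zero.
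\end{introtheorem}

\begin{remarks*}
\mbox{ }

- Theorem \ref{one} has a version without magnetic fields: the domain is determined by the Dirichlet spectra of its cyclic covers branched at $p$, cf.\ Corollary \ref{covers}.

- The assumption in Theorem \ref{four} holds if $p_1,p_2,p_3$ form a sufficiently small equilateral triangle near a given point. Hence it holds outside a proper real analytic set of positions.

- We do not know whether $E$ can always be taken empty, or whether the lowest eigenvalue suffices in Theorem \ref{one}. The proofs use analytic continuation and give no stability estimate.
\end{remarks*}

The three theorems rest on one computation, which occupies the first part of the paper. Let $\cB(\Omega)$ be the Bergman space of square integrable holomorphic functions, with $\langle g,h\rangle=\frac1\pi\int_\Omega g\bar h$, and write $w_l=w-p_l$.

\begin{definition*}
Let $\bN\in\Z_{\geqslant0}^J$. For $1\leqslant j\leqslant N_l$, let $g_{l,j}\in\cB(\Omega)$ be the function of least norm such that
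$$g_{l,j}=jw_l^{j-1}+O(w_l^{N_l})\ \text{ at }p_l,\qquad g_{l,j}=O(w_{l'}^{N_{l'}})\ \text{ at }p_{l'}\quad(l'\neq l).$$
For $0\leqslant r_l\leqslant N_l$, let $\Gamma_{\bN,\br}>0$ be the Gram determinant of the $g_{l,j}$ with $j\leqslant r_l$.
\end{definition*}

\begin{introtheorem}\label{gram}
If two domains with $J$ solenoids satisfy $\zeta(\,\cdot\,;\alpha)=\tilde\zeta(\,\cdot\,;\alpha)$ for all $\alpha\in\cF^J$, then $\Gamma_{\bN,\br}=\tilde\Gamma_{\bN,\br}$ for all $\bN$ and $\br$.
\end{introtheorem}

The spectrum is periodic in the flux, but its analytic continuation is not. As $\alpha$ approaches $-\bN$, some continued eigenvalues tend to zero, and their rates involve the numbers $\Gamma_{\bN,\br}$. In the second part, we recover the domain from these numbers.

\begin{remarks*}
\mbox{ }

- The closest inverse results known to us recover conformal structure. Fay \cite{Fay} continued analytic torsion to complex characters and showed that its divisor determines a closed Riemann surface; we borrow the idea of continuing in the character. Colbois, Provenzano and Savo \cite{CPS} showed that magnetic ground state energies determine the area and conformal class of a closed surface; see \cite{MPS} for annuli. For simply connected domains, which are all conformally equivalent, the problem is to find the conformal factor.

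- Cornelissen and Peyerimhoff \cite{CP} use twisted spectra to detect isometry of finite covers of a common orbifold. Itzykson, Moussa and Luck \cite{IML} and Berry \cite{Berry} expressed values of $\zeta(s;\alpha)$ at integers through the Riemann map and the Green function of the disc. We use the same transplantation in Lemma \ref{path}.
\end{remarks*}

\part{THE SPECTRUM AS A FUNCTION OF THE FLUX}

\section{Notations and preliminaries}

\begin{se}\label{basic}
We recall some standard facts. The spectrum of $H_\alpha$ is $\Z^J$-periodic in $\alpha$, by a change of gauge, and even in $\alpha$, by complex conjugation. By the diamagnetic inequality, $H_\alpha\geqslant\lambda_*$, where $\lambda_*:=\lambda_1(0)$ is the first Dirichlet eigenvalue. For $\alpha\in[0,1)^J$, the form domain consists of those $u\in H_0^1(\Omega)$ for which $u/|w_l|\in L^2$ whenever $\alpha_l\neq0$.

An isometry of the plane changes $\alpha$ at most by a sign, and a relatively closed set of capacity zero does not affect the form domain. So the geometric conditions in Theorems \ref{two}--\ref{four} imply the spectral ones, and only the converses need proof.
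\end{se}

\begin{notations}
After a dilation, applied to both domains, we assume that the unit discs $\DD_l$ around the $p_l$ have disjoint closures in $\Omega$. A smooth, compactly supported change of gauge, linear in $\alpha$, makes $\bA$ equal to $\alpha_l\nabla\arg w_l$ near $\overline{\DD}_l$. If $w_l=re^{i\theta}$, then $H_\alpha$ acts on the $m$-th Fourier mode in $\DD_l$ as
$$-\partial_r^2-r^{-1}\partial_r+\nu^2r^{-2},\qquad \nu=m+\alpha_l.$$
For complex $\alpha$, the symbol $H_\alpha$ denotes the differential expression.

Fix an integer $L\geqslant1$, as large as we please. We call the modes with $0\leqslant m\leqslant L$ \emph{low}, and write $I$ for the set of these pairs $(l,m)$. Let $\cH_0\subset L^2(\Omega)$ consist of the functions whose low modes vanish in all the discs. Let $V$ be the orthogonal projection of $H_0^1(\Omega)$ to $\cH_0$, with the $H^1$-norm of $\Omega\setminus\bigcup\partial\DD_l$. For $u\in V$, let $\gamma u\in\C^I$ be the low modes of the outer trace of $u$ on the circles. The map $\gamma$ is onto, with kernel $V_0=H_0^1(\Omega)\cap\cH_0$. Finally, put
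$$\fh_\alpha(u,v)=\int_{\Omega\setminus\bigcup\partial\DD_l}(\nabla u+i\bA u)\cdot(\nabla\bar v-i\bA\bar v).$$
This form is polynomial in $\alpha$. It is bounded on $V$, because $\int_{\DD_l}|u|^2r^{-2}\leqslant\int_{\DD_l}|\nabla u|^2$ when the mode $m=0$ is absent.
\end{notations}

\begin{se}
Let $Y$ be a function on the punctured discs that has only low modes and is locally $H^2$ up to the circles. Let $y,y'\in\C^I$ be the values and radial derivatives of its modes at $r=1$, and extend $Y$ and $H_\alpha Y$ by zero. Let $u\in V$ and $F\in\cH_0$. By Green's formula, $H_\alpha(u+Y)=F+H_\alpha Y$ holds on $\Omega\setminus\bp$ if and only if
\begin{equation}\label{weak}
\gamma u=y\quad\text{and}\quad \fh_\alpha(u,v)+2\pi\,y'\cdot\overline{\gamma v}=\int_\Omega F\bar v\quad\text{for all }v\in V.
\end{equation}
\end{se}

\begin{lemma}\label{dn}
There are an open rectangle $U\subset\C$ around $[-L,\frac12]$, a number $\lambda_0>0$, and a holomorphic matrix $\Lambda(\alpha,\lambda)$ on $U^J\times\{|\lambda|<\lambda_0\}$ with the following property. If $Y$ is as above and $H_\alpha Y=\lambda Y$ in the punctured discs, then there is $u\in V$ with $(H_\alpha-\lambda)(u+Y)=0$ on $\Omega\setminus\bp$ if and only if
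$$\cL Y:=y'-\Lambda(\alpha,\lambda)y=0.$$
In this case $u$ is unique.
\end{lemma}

\begin{proof}
For $\alpha\in[-L,\frac12]^J$, the modes that are not low satisfy $\nu^2\geqslant cm^2$ with $c>0$, and $\bA$ is bounded outside the discs. Together with the diamagnetic inequality, this shows that $\fh_\alpha$ is uniformly coercive on $V_0$. Hence $\fh_\alpha-\lambda$ is coercive on $V_0$ for nearby complex $\alpha$ and small $\lambda$. So each $y$ has a unique extension $u\in V$ with $\gamma u=y$ and $(\fh_\alpha-\lambda)(u,V_0)=0$, holomorphic in $(\alpha,\lambda)$. Define $\Lambda$ by $(\fh_\alpha-\lambda)(u,v)=-2\pi\,\Lambda y\cdot\overline{\gamma v}$, and apply (\ref{weak}).
\end{proof}

We use the same $L$, $U$ and $\lambda_0$ for both domains, and take $U$ so small that the only integers in it are $-L,\dots,0$.

\section{Continuation to negative flux}

\begin{definition}
For $\nu\notin\{-1,-2,\dots\}$, let
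$$\Phi_\nu(r)=r^\nu\sum_{k\geqslant0}\frac{(-\lambda r^2/4)^k}{k!\,(\nu+1)\cdots(\nu+k)}.$$
This is a multiple of the Bessel function of order $\nu$ at $\sqrt\lambda\,r$. Let $D(\alpha,\lambda)$ be the determinant of the matrix whose column $(l,m)\in I$ is $\cL$ applied to the function $\Phi_{m+\alpha_l}(r)e^{im\theta}$ on $\DD_l$. It is holomorphic where no $\alpha_l$ is a negative integer. We call $\alpha\in U^J$ \emph{regular} if, in addition, $D(\alpha,0)\neq0$.
\end{definition}

Every $\alpha\in[0,\frac12]^J$ is regular, since otherwise Lemma \ref{dn} would give a null vector of $H_\alpha$ in its form domain. So the regular fluxes form the complement of a proper analytic subset of $U^J$, and this complement is connected.

\begin{se}
For $\Re\nu\leqslant-1$, the function $r^\nu$ is not square integrable, so we store the low modes by their coefficients. Let
$$\cH=\cH_0\oplus(\ell^2)^I,\qquad \cH_1=V\oplus\{(x_k)_{k\geqslant0} : ((k+1)^2x_k)\in\ell^2\}^I.$$
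For $x\in\cH$, let $\iota_\alpha x$ be the function on $\Omega\setminus\bp$ obtained by adding to the first component of $x$ the low modes $\sum_kx_kr^{\nu+2k}e^{im\theta}$, one for each $(l,m)\in I$. The map $\iota_\alpha$ is injective. If all $\Re\alpha_l>-1$, it is bounded into $L^2(\Omega)$, by Hilbert's inequality, and holomorphic in $\alpha$.
\end{se}

\begin{proposition}\label{K}
There is a holomorphic family of operators $K_\alpha$ on $\cH$, of Schatten class $S_3$ and defined for all regular $\alpha$, such that:
\begin{enumerate}
\item[\textup{(a)}] For $0<|\lambda|<\lambda_0$, the number $1/\lambda$ is an eigenvalue of $K_\alpha$ if and only if $D(\alpha,\lambda)=0$.
\item[\textup{(b)}] For $\alpha\in[0,\frac12]^J$, we have $\iota_\alpha K_\alpha=H_\alpha^{-1}\iota_\alpha$, and the nonzero eigenvalues of $K_\alpha$, with algebraic multiplicities, are the numbers $1/\lambda_k(\alpha)$.
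\end{enumerate}
\end{proposition}

\begin{proof}
Given $x=(F,(x_k))\in\cH$, we solve $H_\alpha\iota_\alpha X=\iota_\alpha x$ on $\Omega\setminus\bp$ for $X=(u,(u_k))\in\cH_1$. In each low mode the equation reads
$$u_{k+1}=-\frac{x_k}{4(k+1)(k+1+\nu)}\qquad(k\geqslant0).$$
The first condition in (\ref{weak}) is $u_0=\gamma u-\sum_{k\geqslant1}u_k$. The second is then
$$\fh_\alpha(u,v)+2\pi\,(\nu\gamma u)\cdot\overline{\gamma v}=\int_\Omega F\bar v-2\pi\Big(\sum_{k\geqslant1}2k\,u_k\Big)\cdot\overline{\gamma v},$$
where $\nu$ is read as a diagonal matrix. The form on the left is invertible on $V_0$, and its Schur complement is $2\pi(\nu-\Lambda(\alpha,0))$. Since $\det(\nu-\Lambda(\alpha,0))=D(\alpha,0)\neq0$, there is a unique solution $X=:K_\alpha x$, and $K_\alpha\colon\cH\to\cH_1$ is bounded and holomorphic.

The inclusion $\cH_1\to\cH$ has singular values $O(n^{-1/2})$, because $V_0$ has finite codimension in $V$ and embeds in $H_0^1$ of a square. So it lies in $S_3$.

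Now $x=\lambda K_\alpha x$ means that $x\in\cH_1$ and $(H_\alpha-\lambda)\iota_\alpha x=0$. The low modes are then multiples of $\Phi_\nu$, and (a) follows from Lemma \ref{dn}.

For $\alpha\in[0,\frac12]^J$, the function $\iota_\alpha X$ lies in the form domain, which gives the identity in (b). So $\iota_\alpha$ embeds each generalized eigenspace of $K_\alpha$ into the corresponding eigenspace of $H_\alpha^{-1}$. This embedding is onto, since the low modes of an eigenfunction have finite energy and hence are multiples of $\Phi_\nu$.
\end{proof}

\section{A residue computation---Proof of Theorem \ref{gram}}

\begin{proposition}\label{local}
Let $0\leqslant N_l\leqslant L$, and put $\eps_l=\alpha_l+N_l$. Near $(-\bN,0)$ we have
$$D(\alpha,\lambda)=\sum_{0\leqslant\br\leqslant\bN}d_\br(\alpha,\lambda)\prod_l\frac{\lambda^{r_l(r_l+1)/2}}{\eps_l^{r_l}}$$
with holomorphic functions $d_\br$. At the point $(-\bN,0)$, they satisfy $d_0\neq0$ and
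$$\frac{d_\br}{d_0}=\Gamma_{\bN,\br}\prod_l\prod_{j=1}^{r_l}\frac{-1}{4^j\,(j!)^2}.$$
\end{proposition}

\begin{proof}
Consider a column $(l,m)$ with $j:=N_l-m\geqslant1$, so that $\nu=\eps_l-j$. Splitting the series at $k=j$ gives
\begin{equation}\label{split}
\Phi_\nu=\Phi^0+\frac{\lambda^j}{\eps_l}\Phi^1,
\end{equation}
where $\Phi^0$ and $\Phi^1$ are holomorphic in $(\eps_l,\lambda)$. At $\eps_l=\lambda=0$, they equal $r^{-j}$ and $-r^j/(4^jj!(j-1)!)$. The other columns are holomorphic. We expand $D$ multilinearly, and collect the terms in which $\Phi^1$ is chosen for $r_l$ of the columns at $p_l$. This gives the stated expansion. Only the choice $j=1,\dots,r_l$ contributes to $d_\br$ at $\lambda=0$.

It remains to understand $\cL$ at $(-\bN,0)$. There the fluxes are integers, so a single-valued change of gauge turns solutions into harmonic functions. The low modes become $e^{ik\theta}$ with $-N_l\leqslant k\leqslant L-N_l$. Up to constant factors, which cancel in $d_\br/d_0$, the columns of $d_0$ are $\cL(w_l^k)$ for $k$ in this range. The function $r^j$ in $\Phi^1$ becomes $\bar w_l^j$.

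For given principal parts $h_l=\sum_{k=1}^{N_l}c_{l,k}w_l^{-k}$, there is a unique harmonic function $h$ on $\Omega\setminus\bp$ that is in $H_0^1$ near $\partial\Omega$ and such that each $h-h_l$ is harmonic at $p_l$. Then $\partial h/\partial\bar w=\bar g$ on $\Omega\setminus\bp$, with $g\in\cB(\Omega)$. For any $\varphi\in\cB(\Omega)$, we have $\int\varphi\,\partial v/\partial\bar w=0$ for all $v\in H_0^1(\Omega)$. Applying this to $h$ minus cut-offs of the $h_l$, we find
\begin{equation}\label{res}
\langle\varphi,g\rangle=-\sum_l\operatorname{Res}_{p_l}(\varphi h_l).
\end{equation}
So $(c_{l,k})\mapsto\bar g$ is injective, and $g$ runs through the orthogonal complement of the functions that vanish to order $N_l$ at each $p_l$. The $g_{l,j}$ form a basis of this complement.

By Lemma \ref{dn}, a linear relation among the columns $\cL(w_l^k)$ gives such a function $h$ without terms $\bar w_l^j$ for $1\leqslant j\leqslant N_l$. Then $g$ itself vanishes to order $N_l$ at each $p_l$. Hence $g=0$ and $h=0$. This proves $d_0\neq0$.

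Next choose $h$ with $g=g_{l,j}$. The only non-holomorphic term in its low modes is $\bar w_l^j$. Formula (\ref{res}) with $\varphi=g_{l',k}$ gives $kc_{l',k}=-\langle g_{l',k},g_{l,j}\rangle$. Since $\cL$ kills the low modes of $h$, we get
$$\cL(\bar w_l^j)\equiv\sum_{l'}\sum_{k=1}^{N_{l'}}\frac1k\langle g_{l',k},g_{l,j}\rangle\,\cL(w_{l'}^{-k})$$
modulo the columns $\cL(w_{l'}^k)$ with $k\geqslant0$. So $d_\br/d_0$ is a principal minor of the matrix $(\frac1k\langle g_{l',k},g_{l,j}\rangle)$, multiplied by the constants from $\Phi^1$. This is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gram}]
For $k\geqslant3$, the functions $\tr K_\alpha^k$ and $\tr\tilde K_\alpha^k$ are holomorphic on the connected set of fluxes that are regular for both domains. This set contains $0$, and the functions agree on $\cF^J$ by Proposition \ref{K}(b). So they agree throughout. These traces determine $\det_3(1-\lambda K_\alpha)$, and with it the nonzero eigenvalues (\cite{Simon}, Ch.\ 9). By Proposition \ref{K}(a), $D$ and $\tilde D$ have the same zeros over such fluxes. Since $d_0\neq0$, this covers all $\alpha$ near $-\bN$ with all $\eps_l\neq0$.

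Fix $\br$ and an index $l$ with $r_l\geqslant1$, and let $\br^-$ be obtained by lowering $r_l$ by one. Substitute
$$\lambda=\tau^2,\qquad\eps_l=x\tau^{2r_l},\qquad\eps_{l'}=\tau^{2r_{l'}+1}\quad(l'\neq l)$$
in Proposition \ref{local}. The lowest power of $\tau$ occurs exactly in the terms $\br$ and $\br^-$. After division by that power, $D$ is holomorphic at $\tau=0$, with value $x^{-r_l}(x\,d_{\br^-}+d_\br)$. By the implicit function theorem, $D$ vanishes along an arc $x=x(\tau)$ with $x(0)=-d_\br/d_{\br^-}\neq0$. Then $\tilde D$ vanishes along the same arc, so $d_\br/d_{\br^-}=\tilde d_\br/\tilde d_{\br^-}$ at $(-\bN,0)$. The theorem follows by induction from $\Gamma_{\bN,0}=1$.
\end{proof}

\section{Example: one solenoid in a simply connected domain}

\begin{se}
Let $J=1$ and $p=0$, and let $f(z)=\sum_{n\geqslant1}a_nz^n$ map the unit disc $\DD$ conformally onto $\Omega$. The map $g\mapsto(g\circ f)f'$ is unitary from $\cB(\Omega)$ to $\cB(\DD)$. It takes $g_{1,j}$ to the derivative of the Taylor polynomial of degree $N$ of $f^j$. Writing $f^j=\sum_nf_{nj}z^n$, we get
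\begin{equation}\label{minors}
\Gamma_{N,r}=\det\Big(\sum_{n\leqslant N}nf_{nj}\overline{f_{nk}}\Big)_{1\leqslant j,k\leqslant r}.
\end{equation}
In particular, $\Gamma_{N,1}=\sum_{n\leqslant N}n|a_n|^2$. So for every position of the solenoid, one can hear the moduli of all coefficients of the Riemann map.
\end{se}

\begin{se}
For the centred unit disc, $\Gamma_{N,r}=r!$. Proposition \ref{local} then predicts branches of zeros of $D$ with $\alpha+N\sim\lambda^r/(4^rr!(r-1)!)$, for $r=1,\dots,N$. These are indeed the zeros of $\Phi_\nu(1)$ that tend to $0$ as the order $\nu$ tends to $-r$.
\end{se}

\part{RECONSTRUCTION OF THE DOMAIN}

\section{Matching Taylor coefficients with two solenoids}

In this section and the next, $J=2$ and the domains are simply connected. For $\bN=(N,M)$, we put
$$A_{N,M}=\tfrac14\|g_{1,1}\|^2,\qquad B_{N,M}=\tfrac14\|g_{2,1}\|^2,\qquad C_{N,M}=\tfrac1{16}|\langle g_{1,1},g_{2,1}\rangle|^2,$$
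whenever the functions involved are defined.

\begin{proposition}\label{match}
If $A_{N,M}=\tilde A_{N,M}$ for all $N,M\geqslant1$, then a Euclidean isometry maps $(\Omega,\bp)$ to $(\tilde\Omega,\tilde\bp)$.
\end{proposition}

\begin{proof}
Choose the Riemann map with $f(0)=p_1$ and $f(t)=p_2$, where $0<t<1$. After a rigid motion, $f=\sum_{n\geqslant1}a_nz^n$ with $a_1>0$. For a Taylor polynomial $v$ of degree $<N$, let $Q_{N,M}(v)$ be the least squared norm of a function in $\cB(\DD)$ that equals $v+O(z^N)$ and vanishes to order $M$ at $t$. Then $4A_{N,M}=Q_{N,M}(f')$. The Hermitian form $Q_{N,M}$ depends only on $t$, and has a real matrix in the monomial basis.

Let $\varphi(z)=(t-z)/(1-tz)$. The functions that vanish to order $M$ at $t$ have the orthonormal basis $\sqrt{M+k+1}\,\varphi^{M+k}\varphi'$ for $k\geqslant0$. Let $v_k\in\R^N$ be the vector of the first $N$ Taylor coefficients of $\varphi^k\varphi'$, and put
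$$R_1=\sum_kv_kv_k^\top,\qquad R_2=\sum_k(k+1)v_kv_k^\top.$$
The $v_k$ span $\R^N$, so $R_1$ is positive definite. The usual formula for a least norm gives
$$Q_{N,M}(v)=\big\langle(MR_1+R_2)^{-1}[\varphi^{-M}v],[\varphi^{-M}v]\big\rangle,$$
where the brackets denote the first $N$ Taylor coefficients. Since $\varphi'(0)\neq0$, the $k$-th coefficient of $\varphi^{-M}$ is $t^{-M}$ times a polynomial in $M$ of exact degree $k$. So the entries of $Q_{N,M}$ satisfy
\begin{equation}\label{growth}
Q_{N,M}(z^{n-1},z^{N-1})\sim c_{n,N}\,t^{-2M}M^{N-n-1}\qquad(M\to\infty,\ 1\leqslant n\leqslant N),
\end{equation}
with $c_{n,N}\neq0$.

The case $N=1$ shows that $t=\tilde t$. Put $X_{nm}=nm\Re(a_n\overline{a_m}-\tilde a_n\overline{\tilde a_m})$. The hypothesis now reads
$$\sum_{n,m\leqslant N}X_{nm}\,Q_{N,M}(z^{n-1},z^{m-1})=0\qquad\text{for all }N,M.$$
Suppose that $X_{nm}=0$ for $n,m<N$. The entries in (\ref{growth}) have different orders of growth, so $X_{nN}=0$ for all $n\leqslant N$. By induction, all $X_{nm}$ vanish. Thus $a_1=\tilde a_1$, $\Re a_n=\Re\tilde a_n$ and $\Im a_n\Im a_m=\Im\tilde a_n\Im\tilde a_m$. Hence $\tilde f(z)$ is either $f(z)$ or $\overline{f(\bar z)}$. Since $t$ is real, the second solenoids correspond as well.
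\end{proof}

Together with Theorem \ref{gram}, this already proves (ii) $\Rightarrow$ (iii) in Theorem \ref{two}.

\section{Using only the lowest eigenvalue---Proof of Theorem \ref{two}}

We show that analytic continuation of $\lambda_1$ reaches all the branches that carry the numbers $A_{N,M}$. The first step is to continue it down to flux $(-1,0)$.

\begin{lemma}\label{path}
For $-1<a\leqslant0$, the flux $(a,0)$ is regular. The operator $K_{(a,0)}$ has a unique eigenvalue of largest modulus, which is algebraically simple, and its other eigenvalues have modulus at most $1/\lambda_*$. The largest eigenvalue tends to infinity as $a\to-1$.
\end{lemma}

\begin{proof}
The case $a=0$ follows from Proposition \ref{K}(b). We write $K_a$ and $\iota_a$ for the operators at flux $(a,0)$, and use the coordinate $z=re^{i\theta}=f^{-1}(w)$, where $f(0)=p_1$. Then $\bA=a\nabla(\theta+\vartheta)$ for a smooth real function $\vartheta$ on $\Omega$.

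Suppose that $D((a,0),0)=0$. Lemma \ref{dn} gives a nonzero solution of $H_{(a,0)}u=0$ that is smooth at $p_2$. Near $p_1$, the multivalued harmonic function $e^{ia(\theta+\vartheta)}u$ has the form $w_1^{a}\varphi_1+\bar w_1^{1-a}\overline{\varphi_2}$ with $\varphi_1,\varphi_2$ holomorphic. It has the same form in the coordinate $z$. So each Fourier mode of $e^{ia\vartheta}u$ on $\DD$ is a multiple of a single power of $r$. The modes vanish at $r=1$, by the Dirichlet condition and conformal invariance of the Dirichlet integral of $|u|$. Hence $u=0$, a contradiction.

For real $a$, conformal invariance of the energy shows that $H_{(a,0)}^{-1}$ has the kernel
$$e^{-ia(\vartheta(w)-\vartheta(w'))}\,\frac1{4\pi}\sum_{m\in\Z}\omega^m\int_{rr'}^{r/r'}t^{|m+a|}\frac{dt}t\qquad(r<r',\ \omega=e^{i(\theta-\theta')})$$
with respect to area on $\Omega$. For $r>r'$, the upper limit is $r'/r$. Define $T_a$, for $-1<a<1$, by replacing $|a|$ by $a$ in the term $m=0$. Apart from the gauge factor, its kernel is
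$$\cG_a=\frac1{4\pi}\int_{rr'}^{r/r'}\Big(\frac{t^a}{1-t\omega}+\frac{t^{1-a}\bar\omega}{1-t\bar\omega}\Big)\frac{dt}t.$$
We claim that $\iota_aK_a=T_a\iota_a$ for $-1<a\leqslant\frac12$. For $a\geqslant0$, this is Proposition \ref{K}(b). Apply both sides to a vector whose $\cH_0$-component has compact support, and pair with a function in $C_c^\infty(\Omega\setminus\bp)$. The results are analytic in $a$, so the claim follows by density.

Now let $-1<a<0$. Up to the gauge factor, $T_a-H_{(a,0)}^{-1}$ has the rank one kernel
$$(r^a-r^{-a})(r'^{\,a}-r'^{\,-a})/(4\pi|a|).$$
So $T_a$ is positive and compact, with at most one eigenvalue above $1/\lambda_*$, counted with multiplicity. On the other hand, with the Poisson kernel $P=(1-t^2)/|1-t\omega|^2$ we have
$$\Re\cG_a=\frac1{4\pi}\int_{rr'}^{r/r'}\big(P\cosh(a\log t)+\sinh(a\log t)\big)\frac{dt}t,$$
which is strictly decreasing in $a\in(-1,0]$. Let $\phi>0$ be the normalized Dirichlet ground state. Then
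$$\|T_a\|\geqslant\rho(a):=\iint\Re\cG_a\,\phi(w)\phi(w'),$$
where $\rho$ is strictly decreasing and $\rho(0)=1/\lambda_*$.

Let $\tau(a)$ be the spectral radius of $K_a$. It is continuous, since $K_a$ is compact. If $\tau(a)>1/\lambda_*$, then the injectivity of $\iota_a$ shows that $\tau(a)=\|T_a\|\geqslant\rho(a)$, and that the eigenvalues of $K_a$ are as stated. The set of such $a$ is therefore open and closed in $(-1,0)$. Finally, by Proposition \ref{local} with $\bN=(1,0)$, the zero set of $\eps_1D$ near $((-1,0),0)$ is a graph
\begin{equation}\label{graph}
\lambda=(\alpha_1+1)\,u(\alpha),\qquad u\text{ holomorphic and nonzero}.
\end{equation}
So $\tau(a)\to\infty$ as $a\to-1$, and the set is all of $(-1,0)$.
\end{proof}

\begin{se}\label{sheets}
We now describe the relevant branches. Fix $1\leqslant N\leqslant L$, and apply (\ref{split}) only to the columns at $p_1$. Let $x\neq0$, and let $\beta\in U$ not be a negative integer. Then $D((-N+x\lambda,\beta),\lambda)$ extends holomorphically to $\lambda=0$, with a value of the form
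$$e_0(\beta)+e_1(\beta)/x.$$
Let $0\leqslant M\leqslant L$. By Proposition \ref{local}, as $\beta\to-M$ the function $e_0$ has a nonzero limit, and $-e_1/e_0\to A_{N,M}>0$.

Remove from $U$ the negative integers and the zeros of $e_0e_1$. The remaining set $U'$ is connected and contains $0$. The implicit function theorem gives a unique holomorphic solution $x(\beta,\lambda)$ of $D=0$ near $U'\times\{0\}$ with $x(\beta,0)=-e_1/e_0$. We call it the \emph{sheet} $\Sigma^1_N$. Exchanging the solenoids, we define sheets $\Sigma^2_M$.

A sheet of $D$ is \emph{shared} if $\tilde D$ vanishes on it. By the identity theorem, it suffices to check this near one point of $U'\times\{0\}$. If $\Sigma_N^1$ is shared, then $e_1/e_0=\tilde e_1/\tilde e_0$, and hence $A_{N,M}=\tilde A_{N,M}$ for all $M\leqslant L$.
\end{se}

\begin{lemma}\label{link}
Let $1\leqslant N,M\leqslant L$, and assume that $C_{N,M}\neq0$. Then $\Sigma_N^1$ is shared if and only if $\Sigma_M^2$ is shared.
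\end{lemma}

\begin{proof}
We work in the factorial ring of holomorphic germs in $(\eps_1,\eps_2,\lambda)$ at $0$, and drop the indices from $A,B,C$. Put $Z=\eps_1^N\eps_2^MD$ and $\tilde Z=\eps_1^N\eps_2^M\tilde D$. By Proposition \ref{local}, the lowest homogeneous part of $Z$ is a nonzero multiple of $\eps_1^{N-1}\eps_2^{M-1}q$, where
$$q=(\eps_1-A\lambda)(\eps_2-B\lambda)-C\lambda^2.$$
This quadratic form has rank three, so it is irreducible. Hence $Z=Z_1Z_2$, where $Z_1$ is irreducible and the lowest part of $Z_2$ is a monomial $\eps_1^j\eps_2^k$.

Substitute $\eps_2=\delta$, $\lambda=\mu\delta$ and $\eps_1=x\mu\delta$. Then $D$ becomes holomorphic near $(x,\mu,\delta)=(A,0,0)$, with value $d_0(1-A/x)$ at $\mu=\delta=0$. So $D=0$ has a solution $x=X(\mu,\delta)$ with $X(0,0)=A$. Put
$$\psi(\mu,\delta)=(\mu\delta X(\mu,\delta),\,\delta,\,\mu\delta).$$
Near a point $(0,\delta)$ with small $\delta\neq0$, this map parametrizes $\Sigma_N^1$, by the uniqueness in \ref{sheets}. Thus $\Sigma_N^1$ is shared if and only if $\tilde Z\circ\psi=0$.

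We have $Z_2\circ\psi=\delta^{j+k}(\mu^jX^j+O(\delta))\not\equiv0$, so $Z_1\circ\psi=0$. The map $\psi$ has generic rank two, whereas two coprime germs have a common zero set of dimension at most one. Hence $\Sigma_N^1$ is shared if and only if $Z_1$ divides $\tilde Z$. By symmetry, the same criterion holds for $\Sigma_M^2$.
\end{proof}

\begin{lemma}\label{nonzero}
We have $C_{N,M}\neq0$ for all but finitely many pairs $N,M\geqslant1$.
\end{lemma}

\begin{proof}
The function $g_{1,1}+g_{2,1}$ has least norm among those with the same jets as the constant $1$. So if $C_{N,M}=0$, both summands have norm at most $\|1\|$. If this happens along a sequence with $M\to\infty$, then a weak limit of $g_{1,1}$ equals $1$ at $p_1$ and vanishes to infinite order at $p_2$, which is impossible. If $N\to\infty$, we use $g_{2,1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By \ref{basic}, it remains to prove (i) $\Rightarrow$ (iii). By Lemma \ref{path}, the reciprocal of the largest eigenvalue of $K_\alpha$ is holomorphic on a connected neighbourhood of $(-1,0]\times\{0\}$ in $\C^2$. It equals $\lambda_1(\alpha)$ for small nonnegative fluxes. By (i), this function is the same for both domains.

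Near $(a,0)$ with $a$ close to $-1$, the function is given by (\ref{graph}). By Proposition \ref{K}(a), $\tilde D$ vanishes on an open part of that graph. Hence $\eps_1\tilde D$ vanishes on all of it, and $\Sigma_1^1$ is shared.

Take $L$ so large that $C_{N,L}\neq0$ for all $N\geqslant1$. By Lemma \ref{link}, the sheet $\Sigma_L^2$ is shared, and then so is $\Sigma_N^1$ for every $N\leqslant L$. Thus $A_{N,M}=\tilde A_{N,M}$ for all $N,M\leqslant L$. Since $L$ is arbitrarily large, Proposition \ref{match} applies.
\end{proof}

\section{One solenoid---Proof of Theorem \ref{one}}

By Theorem \ref{gram}, the two Riemann maps have the same minors (\ref{minors}). In particular $|a_1|=|\tilde a_1|$, so we may normalize $p=\tilde p=0$ and $a_1=\tilde a_1=1$. We remain free to replace either map by a rotation $\bar\omega f(\omega z)$ with $|\omega|=1$, or by the reflection $\overline{f(\bar z)}$.

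\begin{notations}
Write $f^2=\sum b_nz^n$, and let $f^{-1}=\sum c_nw^n$ be the inverse map. Put
$$\sigma_N=\sum_{n<N}nb_n\overline{a_n},\qquad W_N=\Im\big((a_N+c_N)\,\overline{b_N}\,\sigma_N\big).$$
The numbers $W_N$ and $|a_2|^2$ are invariant under rotations. For fixed $\Omega$, they are therefore real analytic functions of $p$. If a rotation of $f$ has real coefficients, then $W_N=0$.
\end{notations}

\begin{lemma}\label{step}
Let $N\geqslant3$, and suppose that $a_n=\tilde a_n$ for $n<N$. Then $x=\tilde a_N-a_N$ satisfies
$$|a_N+x|=|a_N|,\qquad\Re(\overline{\sigma_N}\,b_N\,\bar x)=0,\qquad\Re((a_N+c_N)\bar x)=0.$$
In particular, $x=0$ if $W_N\neq0$.
\end{lemma}

\begin{proof}
The triangular matrices $(f_{nj})_{n,j\leqslant N}$ of the two maps differ only in the entry $f_{N1}=a_N$. The first equation comes from $\Gamma_{N,1}$. The second then follows from
$$\Gamma_{N,2}=\Gamma_{N,1}\sum_{n\leqslant N}n|b_n|^2-|\sigma_N+Nb_N\overline{a_N}|^2.$$
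The inverse of $(f_{nj})$ is the corresponding matrix $(c_{nj})$ of the map $f^{-1}$. By Cramer's rule,
$$\Gamma_{N,N-1}/\Gamma_{N,N}=\sum_{j\leqslant N}|c_{Nj}|^2/j.$$
The terms with $j\geqslant2$ involve only $a_1,\dots,a_{N-1}$, and $\tilde c_N=c_N-x$. So $|c_N-x|=|c_N|$. Together with the first equation, this gives the third. If $W_N\neq0$, then $x$ is orthogonal to two independent vectors of the plane.
\end{proof}

\begin{proposition}\label{W}
If $\Omega$ is not a disc and $N\geqslant4$, then $W_N$ does not vanish identically on $\Omega$.
\end{proposition}

For an analytic boundary, we could expand $W_N$ as $p$ approaches $\partial\Omega$. The proof carries out this expansion algebraically, so that no regularity is needed.

\begin{proof}
\emph{Step 1: linearization.} Put $y=z/(1-z)$ and $f=y+\sum_{k\geqslant2}t_ky^k$. Then $2iW_N$ is a polynomial in the $t_k$ and $\bar t_k$, antisymmetric under their exchange. Let $\kappa_k$ be the coefficient of its linear term $t_k$. At $f=y$, we have
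$$a_n=1,\qquad b_n=n-1,\qquad c_N=(-1)^{N-1},\qquad\sigma_N=2\tbinom N3.$$
Let a dot denote $\partial/\partial t_k-\partial/\partial\bar t_k$ at this point. The coefficient of $z^n$ in $y^k$ is $\binom{n-1}{k-1}$, and the variation of $f^{-1}$ is $-w^k/(1+w)^2$. For $k=3,4$, this gives
$$\dot a_N=\tbinom{N-1}{k-1},\qquad\dot c_N=(-1)^{N-k+1}(N-k+1),\qquad\dot{\bar b}_N=-2\tbinom{N-1}k,$$
$$\dot\sigma_N=\sum_{n<N}n\Big(2\tbinom{n-1}k-(n-1)\tbinom{n-1}{k-1}\Big)=-(k-2)(k+1)\tbinom N{k+2}-k(k-1)\tbinom N{k+1}.$$
The number $\kappa_k$ is obtained by applying the dot to $(a_N+c_N)\overline{b_N}\sigma_N$. After division by $b_N\sigma_N$, we find the following values:
$$\begin{array}{l|cc}
&\kappa_3&2\kappa_3+\kappa_4\\ \hline
N\text{ even}&\frac12(N+1)(N-2)&\frac16(N+1)N(N-1)\\[2pt]
N\text{ odd}&-\frac{11}{30}(N+1)(N-3)&-\frac1{12}(N+1)N(N-3)
\end{array}$$
None of them vanishes for $N\geqslant4$.

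Expand the Schwarzian derivative as $\{f,y\}=\sum_ks_ky^k$. We use $t_2,s_0,s_1,\dots$ as new coordinates, and give them and their conjugates the weights $1,2,3,\dots$. To first order, $s_0=6t_3$ and $s_1=24t_4$. If all $s_k$ vanish, then $f=z/(1-cz)$ for some $c$, so $W_N=0$. By antisymmetry, modulo terms of weight at least $4$,
\begin{equation}\label{weights}
2iW_N\equiv\frac{\kappa_3}6(s_0-\bar s_0)+\frac{\kappa_4}{24}(s_1-\bar s_1)+\mu_1(t_2s_0-\bar t_2\bar s_0)+\mu_2(\bar t_2s_0-t_2\bar s_0)
\end{equation}
for some constants $\mu_1,\mu_2$.

\emph{Step 2: a formal boundary expansion.} Suppose that $W_N\equiv0$. Let $h$ map the upper half plane conformally onto $\Omega$, let $S$ be its Schwarzian derivative, and put $P=h''/h'$. We write $\varphi^*(\eta)=\overline{\varphi(\bar\eta)}$. At $p=h(\xi)$, put $\eta=\bar\xi$ and $\delta=\xi-\eta$. We can take $f=(h(\xi+\delta y)-h(\xi))/(\delta h'(\xi))$, so that
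$$t_2=\frac\delta2P(\xi),\quad s_k=\frac{\delta^{k+2}}{k!}S^{(k)}(\xi),\quad\bar t_2=-\frac\delta2P^*(\eta),\quad\bar s_k=\frac{(-\delta)^{k+2}}{k!}S^{*(k)}(\eta).$$
The resulting expression for $W_N$ is holomorphic in $(\xi,\eta)$ and vanishes for $\eta=\bar\xi$. So it vanishes for independent $\xi$ and $\eta$. It is therefore zero in $\mathcal M_+\otimes_\C\mathcal M_-$, where $\mathcal M_\pm$ are the fields of meromorphic functions on the two half planes.

Both fields contain the rational functions $\C(x)$. Put $\mathcal R=\mathcal M_+\otimes_{\C(x)}\mathcal M_-$, and apply the ring homomorphism
$$\mathcal M_+\otimes_\C\mathcal M_-\to\mathcal R[[\delta]],\qquad\varphi\otimes\psi\mapsto\sum_k\frac{\delta^k}{k!}\,\varphi^{(k)}\otimes\psi,$$
which sends $\xi-\eta$ to $\delta$. In $\mathcal R$, an equality $\varphi\otimes1=1\otimes\psi$ holds only if $\varphi$ and $\psi$ are the same rational function.

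By (\ref{weights}), the coefficient of $\delta^2$ is $\frac16\kappa_3(S-S^*)$. So $S=S^*$ is a real rational function. It is nonzero, since $\Omega$ is not a disc. The coefficient of $\delta^3$ is now
$$\tfrac1{12}(2\kappa_3+\kappa_4)\,S'+\tfrac12(\mu_1-\mu_2)(P+P^*)S.$$
This computation also applies to the strip $h=\log x$, for which $W_N\equiv0$ by symmetry and $S'=(P+P^*)S=-x^{-3}$. So the two constants are opposite. For our domain we conclude that $P+P^*=S'/S$ in $\mathcal R$. Hence $P$ is rational too, and this is an identity of rational functions.

\emph{Step 3: a symmetry.} Since $P$ is rational, $h$ extends conformally across some real interval. There, $S=c|h'|^2$ for a real constant $c$, by the last identity. Since $S$ is real, the image of the interval is an arc of a circle or line. Write $h(x)=\ell(s(x))$, where $\ell$ parametrizes this arc by its length, so that $\{\ell,s\}$ is constant. By the chain rule, $\{x,s\}=\{\ell,s\}-c$ is constant as well.

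For small real $\tau$, we thus have $x(s+\tau)=m_\tau(x(s))$ with $m_\tau\in\mathrm{PSL}_2(\R)$. Also $\ell(s+\tau)=R_\tau\ell(s)$ for a nontrivial one-parameter group of rigid motions $R_\tau$. So $h\circ m_\tau=R_\tau\circ h$ on an interval, and hence on the half plane. Therefore $\Omega$ is invariant under all $R_\tau$. Being bounded and simply connected, it is a disc, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
We know that $|a_n|=|\tilde a_n|$ for all $n$. We rotate both maps so that $a_2=\tilde a_2\geqslant0$.

If $\Omega$ is a disc, take $E=\emptyset$. Then $a_n=a_2^{n-1}$. If $a_2=0$, we are done. Otherwise $a_N$, $b_N$ and $\sigma_N$ are positive for $N\geqslant3$, and the first two equations of Lemma \ref{step} give $\tilde f=f$ by induction.

If $\Omega$ is not a disc, let $E$ be the union of the zero sets of $|a_2|^2$ and of the $W_N$ with $N\geqslant4$. In the notation of the previous proof, $|a_2|=|1+\frac12(\xi-\bar\xi)P(\xi)|$, which is not identically zero since $P$ is holomorphic. With Proposition \ref{W}, this shows that $E$ is a countable union of proper real analytic subsets. So it is meagre and has measure zero.

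Let $p\notin E$. Since $a_3+c_3=2a_2^2>0$, Lemma \ref{step} shows that $\tilde a_3$ is $a_3$ or $\overline{a_3}$. After reflecting $\tilde f$ if necessary, $\tilde a_3=a_3$. The last statement of the lemma now gives $\tilde a_N=a_N$ for all $N\geqslant4$.
\end{proof}

Let $\Omega_n$ be the connected $n$-fold cover of $\Omega\setminus\{p\}$, with the lifted flat metric and the Friedrichs Laplacian.

\begin{corollary}\label{covers}
In the situation of Theorem \ref{one}, suppose that $\Omega_n$ and $\tilde\Omega_n$ are isospectral for all $n\geqslant1$. Then a Euclidean isometry maps $(\Omega,p)$ to $(\tilde\Omega,\tilde p)$.
\end{corollary}

\begin{proof}
Fix an integer $k\geqslant3$, and put $u(\alpha)=\zeta(k;\alpha)-\tilde\zeta(k;\alpha)$. This function is even and periodic, and it is smooth on $[0,\frac12]$ by Proposition \ref{K}. So its Fourier coefficients satisfy $\hat u(m)=\hat u(-m)=O(m^{-2})$. The spectrum of $\Omega_n$ is the union of the spectra of the $H_{j/n}$ for $j\in\Z/n\Z$. Hence
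$$0=\frac1n\sum_ju(j/n)=\hat u(0)+2\sum_{m\geqslant1}\hat u(mn).$$
Letting $n\to\infty$ gives $\hat u(0)=0$, and M\"obius inversion then gives $u=0$. The values at integers $k\geqslant3$ determine the spectrum, so Theorem \ref{one} applies.
\end{proof}

\section{Domains with holes---Proof of Theorem \ref{four}}

We put $p_1=\tilde p_1=0$. For $l=2,3,4$, let $G_l=-\log|w_l|+O(1)$ be the Green function of $\Omega$ with pole $p_l$. For $\bs=(s_2,s_3,s_4)\in\R_{\geqslant0}^3$ and $0<r<1$, set
$$G_\bs=\sum_ls_lG_l,\qquad m(r,\bs)=\min_{|w|=r}G_\bs(w).$$

\begin{lemma}\label{minimum}
The numbers $\Gamma_{\bN,\br}$ determine the function $m$.
\end{lemma}

\begin{proof}
For $\bM\in\Z_{\geqslant0}^3$, let $(e_k)$ be an orthonormal basis of the functions in $\cB(\Omega)$ that vanish to orders $\bM$ at $p_2,p_3,p_4$. Put $k_\bM=\sum_k|e_k|^2$. For $\bN=(N,\bM)$, the quotient
$$\Gamma_{\bN,(N,0,0,0)}/\Gamma_{\bN,(N-1,0,0,0)}$$
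is the least squared norm of such a function whose coefficient of $w^{N-1}$ equals $N$. So it determines the sum over $k$ of the squared moduli of this coefficient of $e_k$. By Parseval's formula, we know the mean of $k_\bM$ on the circle $|w|=r$.

We now use the approximation argument of Demailly \cite{Demailly} to show that, for integral $\bs$,
\begin{equation}\label{approx}
\frac1{2n}\log k_{n\bs}\to-G_\bs\qquad\text{uniformly on }|w|=r.
\end{equation}
The Ohsawa--Takegoshi theorem \cite{OT} provides a constant $C=C(\Omega)$ with the following property: for every subharmonic $\varphi$ and every $w$ with $\varphi(w)>-\infty$, there is a holomorphic $g$ with $g(w)=1$ and $\int_\Omega|g|^2e^{-\varphi}\leqslant Ce^{-\varphi(w)}$. For $\varphi=-2nG_\bs\leqslant0$, such a $g$ vanishes to orders $n\bs$. Hence $k_{n\bs}\geqslant\pi C^{-1}e^{-2nG_\bs}$.

Conversely, let $\Omega'\Subset\Omega$ be a smooth domain containing the discs $\DD_l$. The unit ball of $\cB(\Omega)$ is uniformly bounded on $\Omega'$. So the maximum principle gives $k_{n\bs}\leqslant C'e^{-2nG'_\bs}$, where $G'_\bs$ is formed on $\Omega'$. Letting $\Omega'$ exhaust $\Omega$ proves (\ref{approx}).

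The exponential rate of the mean of $k_{n\bs}$ thus determines $m(r,\bs)$ for integral $\bs$. Homogeneity and continuity give all $\bs$.
\end{proof}

\begin{lemma}\label{wronskian}
Let $\mathcal V$ be the real span of $G_1:=-\log|w|$ and $G_2,G_3,G_4$. The map $\mathcal V\to\C^2$, $u\mapsto(\partial_wu,\partial_w^2u)$, is bijective at a dense set of points of $\Omega\setminus\bp$.
\end{lemma}

\begin{proof}
The function $\varphi_l=\partial_wG_l$ is meromorphic on $\Omega$, with a simple pole at $p_l$ and no other. Put $\varphi=(\varphi_1,\dots,\varphi_4)$. If the lemma fails, then $\det(\varphi,\varphi',\bar\varphi,\overline{\varphi'})$ vanishes on an open set. Hence
$$\det\big(\varphi(w),\varphi'(w),\overline{\varphi(v)},\overline{\varphi'(v)}\big)=0$$
for independent $w$ and $v$. Put $\chi=(\varphi_1,\varphi_2,\varphi_3)$. The coefficient of the double pole at $v=p_4$ gives $\det(\chi,\chi',\overline{\chi(p_4)})\equiv0$, and $\chi(p_4)\neq0$ because $\varphi_1=-1/(2w)$. So the two components of $\chi$ modulo the vector $\overline{\chi(p_4)}$ have zero Wronskian. This makes $\varphi_1,\varphi_2,\varphi_3$ linearly dependent, which is impossible, since their poles are distinct.
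\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Theorem \ref{gram} and Lemma \ref{minimum}, we have $m=\tilde m$. Since
$$m(r,\bs)=G_\bs(0)-r|\nabla G_\bs(0)|+O(r^2),$$
the vectors $\nabla G_l(0)$ and $\nabla\tilde G_l(0)$, for $l=2,3,4$, have the same Gram matrix. By our assumption, there is $\bs^0\in\R_{>0}^3$ such that $\nabla G_{\bs^0}(0)$ and $\nabla G_2(0)$ are independent. The same then holds for $\tilde\Omega$.

The function $(G_\bs(re^{i\theta})-G_\bs(0))/r$ is smooth up to $r=0$. So for $(r,\bs)$ near $(0,\bs^0)$, it has a unique and nondegenerate minimum at an angle $\theta(r,\bs)$, and $\partial\theta/\partial s_2\neq0$. For fixed $s_3,s_4$ and small $r>0$, the minimum point $w(r,\bs)$ therefore depends on $(r,s_2)$ by a local diffeomorphism. So does $\tilde w(r,\bs)$. Let $\psi\colon w(r,\bs)\mapsto\tilde w(r,\bs)$ be the resulting diffeomorphism of small connected open sets. We have $|\psi(w)|=|w|$ and $\partial m/\partial s_l=G_l(w(r,\bs))$. Hence
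$$G_l=\tilde G_l\circ\psi\qquad(l=1,2,3,4).$$

At a point as in Lemma \ref{wronskian}, every traceless symmetric matrix is the Hessian of some $u\in\mathcal V$ with zero gradient. Since $u\circ\psi^{-1}$ is harmonic, the linear map $d\psi^{-1}$ pulls traceless quadratic forms back to traceless ones. So it is a similarity. By density, $\psi$ is holomorphic or antiholomorphic. As $|\psi(w)|=|w|$, it is a rotation or a reflection, and we may move $\tilde\Omega$ so that $\psi$ is the identity.

Now $G_l=\tilde G_l$ on the component $O$ of $\Omega\cap\tilde\Omega$ that contains $0$. The set $\Omega\cap\partial O$ lies in $\partial\tilde\Omega$. The function $\tilde G_2$ cannot tend to zero at any of its points, because $G_2>0$ on $\Omega$. A Green function tends to zero at all boundary points outside a set of capacity zero, and a relatively closed set of capacity zero does not disconnect a domain (\cite{Ransford}, Chs.\ 3 and 4). Hence $\Omega\setminus O$ has capacity zero. By symmetry, so has $\tilde\Omega\setminus O$. Finally, $O$ is dense in both domains, so $G_l$ and $\tilde G_l$ have the same pole. Thus $\bp=\tilde\bp$.
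\end{proof}

\begin{thebibliography}{99}

\bibitem{Berry}
Michael V. Berry, \emph{Spectral zeta functions for Aharonov--Bohm quantum billiards}, J. Phys. A \textbf{19} (1986), 2281--2296.

\bibitem{CPS}
Bruno Colbois, Luigi Provenzano, and Alessandro Savo, \emph{Magnetic ground states and the conformal class of a surface}, arXiv:2503.16940.

\bibitem{CdJ}
Gunther Cornelissen and Jan Willem de Jong, \emph{The spectral length of a map between Riemannian manifolds}, arXiv:1007.0907.

\bibitem{CdSLMS}
Gunther Cornelissen, Bart de Smit, Xin Li, Matilde Marcolli, and Harry Smit, \emph{Characterization of global fields by Dirichlet $L$-series}, Res. Number Theory \textbf{5} (2019), Art.~7.

\bibitem{CP}
Gunther Cornelissen and Norbert Peyerimhoff, \emph{Twisted isospectrality, homological wideness and isometry}, arXiv:2107.00253.

\bibitem{Demailly}
Jean-Pierre Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

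\bibitem{Fay}
John Fay, \emph{Analytic torsion and Prym differentials}, Riemann surfaces and related topics, Ann. of Math. Stud., vol.~97, Princeton Univ. Press, 1981, pp.~107--122.

\bibitem{GWW}
Carolyn Gordon, David Webb, and Scott Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. \textbf{110} (1992), 1--22.

\bibitem{HZ}
Hamid Hezari and Steve Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. (2) \textbf{196} (2022), 1083--1134.

\bibitem{IML}
Claude Itzykson, Pierre Moussa, and Jean-Marc Luck, \emph{Sum rules for quantum billiards}, J. Phys. A \textbf{19} (1986), L111--L115.

\bibitem{Kac}
Mark Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly \textbf{73} (1966), no.~4, part II, 1--23.

\bibitem{MPS}
Marco Michetti, Luigi Provenzano, and Alessandro Savo, \emph{Isoperimetric inequalities and sharp upper bounds for Aharonov--Bohm eigenvalues on surfaces}, arXiv:2604.11718.

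\bibitem{OT}
Takeo Ohsawa and Kensho Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem{Ransford}
Thomas Ransford, \emph{Potential theory in the complex plane}, London Math. Soc. Student Texts, vol.~28, Cambridge Univ. Press, 1995.

\bibitem{Simon}
Barry Simon, \emph{Trace ideals and their applications}, 2nd ed., Math. Surveys Monogr., vol.~120, Amer. Math. Soc., 2005.

\bibitem{Zelditch}
Steve Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\Z_2$-symmetric domains}, Ann. of Math. (2) \textbf{170} (2009), 205--269.

\end{thebibliography}

\end{document}
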